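\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{obs}[thm]{Observation}
\newtheorem{prob}{Problem}
\newtheorem*{Mink}{Minkowski's inequality}
\theoremstyle{definition}\newtheorem*{defn}{Definition}

\def\Pr{\mathbb{P}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\E{\mathcal{E}}
\def\G{\mathcal{G}}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\eps{\varepsilon}
\def\<{\langle}
\def\>{\rangle}

\begin{document}
\title[A Wulff construction for bootstrap percolation]{A Wulff construction and the second term for bootstrap percolation with polygonal droplets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In threshold bootstrap percolation a site becomes infected as soon as its neighbourhood contains $\theta$ infected sites. We run this process on the $n\times n$ torus, starting from a random set of density $p$. The neighbourhood is that of the triangular lattice, or any convex set with the symmetries of the square, and $\theta$ is the smallest threshold at which no finite set can grow for ever. We prove that the critical probability is $\lambda/\log n-\Theta\big((\log n)^{-3/2}\big)$, and we find $\lambda$ explicitly: it is half the integral of the areas of a one-parameter family of Wulff shapes. The order of the second term was previously known only for a few rules with rectangular droplets. Our theorem includes the four-out-of-eight rule, with octagonal droplets, which Gravner, Holroyd and Morris singled out as an obstacle to their method.
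\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Bootstrap percolation, introduced by Chalupa, Leath and Reich~\cite{CLR}, is one of the simplest models of metastability. A sparse random set of infected sites makes almost no progress, except at a few rare places where a `critical droplet' forms and goes on to invade the whole system. When droplets are rectangles, the probability of this event is now known with great precision. In this paper we give a method that also applies to hexagons and octagons. It finds the cheapest way for a droplet to grow, and it determines the first term of the critical probability exactly and the second up to a constant factor.

Let $N\subset\ZZ^2\setminus\{0\}$ be a finite set with $N=-N$, and call the elements of $x+N$ the \emph{neighbours} of $x$. Given a threshold $\theta$ and a subset $A$ of $\ZZ^2$, or of the torus $\ZZ_n^2$, let $A_0=A$ and
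$$A_{j+1}\;=\;A_j\cup\big\{x\,:\,|(x+N)\cap A_j|\ge\theta\big\}.$$
We say that $A$ \emph{percolates} if every site belongs to some $A_j$. Under the measure $\Pr_p$ each site belongs to $A$ independently with probability $p$. We shall always take
$$\theta\;=\;1+\min_u\big|\{x\in N\,:\,u\cdot x>0\}\big|,$$
where $u$ ranges over the primitive vectors of $\ZZ^2$. This is the smallest threshold at which no finite set can grow for ever. Define
$$p_c(\ZZ_n^2,N)\;:=\;\inf\big\{p\,:\,\Pr_p(A\text{ percolates in }\ZZ_n^2)\ge1/2\big\}.$$

When $N$ consists of the four nearest neighbours, Aizenman and Lebowitz~\cite{AL} showed that $p_c$ has order $1/\log n$, and Holroyd~\cite{Hol} proved that $p_c\log n\to\pi^2/18$. The convergence is very slow. Gravner and Holroyd~\cite{GH} found a negative correction of order at least $(\log n)^{-3/2}$. Gravner, Holroyd and Morris~\cite{GHM} showed that this is sharp up to a power of $\log\log n$, and Hartarsky and Morris~\cite{HM} removed that factor. Still finer results for the nearest-neighbour, Frob\"ose and modified models are due to Hartarsky and Teixeira~\cite{HT} and to Hartarsky, Maura and Teixeira~\cite{HMT}. For cross-shaped neighbourhoods see~\cite{BM,GHM,HLR}.

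In all of these models the droplets are rectangles. Much less is known about general neighbourhoods, whose study goes back to Gravner and Griffeath~\cite{GG}. The order of $p_c$ is given by the universality theorem of~\cite{BDMS}. Duminil-Copin and Hartarsky~\cite{DCH} proved a sharp threshold for a class of rules which contains ours, with the constant defined implicitly by a variational problem. Gravner, Holroyd and Morris~\cite[Section~5]{GHM} raised the question of second-order bounds for such rules, and explained why their proof fails for the rule `four out of eight'.

Say that $N$ is \emph{standard} if either
\begin{itemize}
\item $N\neq\emptyset$ is the set of non-zero lattice points in a bounded convex set which is invariant under the eight symmetries of the square, or
\item $N=\{\pm(1,0),\pm(0,1),\pm(1,1)\}$, which gives the triangular lattice.
\end{itemize}
The first family contains all $\ell^s$-balls, and in particular the \emph{boxes} $\{-\rho,\dots,\rho\}^2\setminus\{0\}$. The box with $\rho=1$ gives the four-out-of-eight rule.

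Let $S$ be the set of \emph{stable directions}, that is, the primitive vectors $u$ which attain the minimum in the definition of $\theta$. For $u\in S$ let $k_u=1+\max_{x\in N}u\cdot x$, and let $u^\perp$ be the rotation of $u$ through a right angle. Following Holroyd, Liggett and Romik~\cite{HLR}, define $g_k(z)$ for $z>0$ by
\begin{equation}\label{gdef}
\sum_{a=1}^k e^{-(a-1)z}\big(1-e^{-z}\big)e^{a g_k(z)}\;=\;1.
\end{equation}
This function is decreasing and strictly convex. Let $m_k$ be the inverse function of $-g_k'$, and abbreviate $g_u=g_{k_u}$ and $m_u=m_{k_u}$. For $t>0$, the \emph{Wulff shape} $Z_t$ is the convex polygon, centred at the origin, whose sides are the vectors $m_u(t)u^\perp$ for $u\in S$. Writing $|\cdot|$ for area, set
\begin{equation}\label{lambda}
\lambda\;:=\;\frac12\int_0^\infty|Z_t|\,dt\;=\;\frac1{16}\sum_{u,v\in S}|\det(u,v)|\int_0^\infty m_u(t)m_v(t)\,dt.
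\end{equation}

\begin{thm}\label{main}
For every standard neighbourhood $N$ there exist $C>c>0$ such that
$$\frac{\lambda}{\log n}-\frac{C}{(\log n)^{3/2}}\;\le\;p_c(\ZZ_n^2,N)\;\le\;\frac{\lambda}{\log n}-\frac{c}{(\log n)^{3/2}}$$
for all sufficiently large $n$, where $\lambda$ is given by~\eqref{lambda}.
\end{thm}

It was shown in~\cite{HLR} that $\int_0^\infty g_k=\pi^2/(3k(k+1))$, and this integral equals $\frac12\int_0^\infty m_k^2$ by~\eqref{layer} below. Hence $\lambda=\pi^2/6$ for the triangular lattice. For the box of range $\rho$,
$$\lambda\;=\;\frac{\pi^2}{3(\rho+1)(\rho+2)}+\frac{\pi^2}{3(\rho+1)(2\rho+1)}+2\int_0^\infty m_{\rho+1}(t)\,m_{2\rho+1}(t)\,dt.$$
For four nearest neighbours we obtain a short new proof of the theorem of~\cite{HM}, on the torus.

To explain~\eqref{lambda} we need a few definitions. For a non-empty compact set $X\subset\RR^2$, let $h_u(X)=\max_{x\in X}u\cdot x$, and let
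$$\<X\>\;=\;\big\{x\in\RR^2\,:\,u\cdot x\le h_u(X)\text{ for all }u\in S\big\}.$$
A set of this form is a \emph{droplet}. \emph{Side $u$} of a droplet $D$ is its intersection with the line $u\cdot x=h_u(D)$, and $a_u(D)$ is the length of this side divided by $\|u\|_2$. A \emph{path} is an increasing family of droplets $D_\tau$ whose support numbers $h_u$ are locally Lipschitz in $\tau$. Along a path,
\begin{equation}\label{area}
d|D|\;=\;\sum_{u\in S}a_u\,dh_u.
\end{equation}
Roughly speaking, a side with $a$ sites advances with probability $e^{-g_u(pa)}$ per lattice line. The first term in Theorem~\ref{main} therefore comes from the following statement.

\begin{thm}\label{wulff}
Every path which starts at a point and is unbounded satisfies
$$\int\sum_{u\in S}g_u(a_u)\,dh_u\;\ge\;\int_0^\infty|Z_t|\,dt.$$
Equality holds for the path formed by the Wulff shapes, as $t$ decreases from $\infty$ to $0$. Any path attaining equality passes through a translate of every $Z_t$.
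\end{thm}

The main idea of the paper is to write this cost as a superposition, over $t$, of classical nucleation problems. In the problem with parameter $t$ the free energy is a weighted perimeter minus the area, and the critical droplet is $Z_t$, much as in the theory of Schonmann and Shlosman~\cite{SS} for the Ising model. Integrating over $t$ gives an explicit potential on droplets, which is strictly subadditive when two large droplets merge. It replaces the hierarchies and pods of~\cite{Hol}.

Several other ideas are borrowed. The scale $p^{-1/2}$ and the penalty for having several large seeds come from~\cite{GHM}. Reducing to a single growing droplet is central to~\cite{HM,HT}, and a truncated cost function appears in~\cite{HMT}. Our upper bound on $p_c$ adapts the detours of~\cite{GH}, using droplets with rounded corners as in~\cite{BSU}.

From now on $N$ is a fixed standard neighbourhood, $p$ is sufficiently small, and $q=-\log(1-p)$. The positive constants $c$ and $C$, and those implicit in $O(\cdot)$ and $\asymp$, depend only on $N$ and may change from line to line. We call $u\cdot x$ the \emph{height} of $x$ in direction $u$. The \emph{size} of a droplet is
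$$\phi(D)\;=\;\sum_{u\in S}\frac{h_u(D)}{k_u};$$
it is translation invariant and comparable to the diameter. Let $\kappa=1/\max_u k_u$, and let $L=C_Lp^{-1}\log(1/p)$, where $C_L$ is a large constant. We use Harris's inequality~\cite{Har}, that increasing events are positively correlated. We also use the BK inequality~\cite{vBK}, that the probability that increasing events occur disjointly is at most the product of their probabilities.

Section~\ref{seedsec} studies how droplets merge, and bounds the probability of a small droplet. Section~\ref{wulffsec} proves Theorem~\ref{wulff} and constructs the potential, and Section~\ref{growsec} deals with a droplet that absorbs small pieces. We prove Theorem~\ref{main} in Section~\ref{proofsec}, and list some open questions in Section~\ref{Qsec}.

\section{Merging, and a lemma on seeds}\label{seedsec}

We first record some properties of standard neighbourhoods.

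\begin{obs}\label{Nobs}
If $jv\in N$, where $v\in\ZZ^2$ and $j\ge1$ is an integer, then $v,2v,\dots,jv\in N$. For each $u\in S$ we have $u^\perp\in N$, and the number $n_u(j)$ of elements of $N$ at height $j$ is non-increasing in $j\ge1$. The set $S$ has six elements for the triangular lattice, eight for a box (the axes and diagonals), and four otherwise.
\end{obs}

\begin{proof}
The triangular lattice is checked directly. In the other case, let $\rho$ be the largest coordinate of a point of $N$. Then $(\rho,0)\in N$, by convexity and symmetry. A direction $u$ is stable when the ray through $u^\perp$ contains as many points of $N$ as possible. This ray contains at most $\rho/\|u\|_\infty$ of them. So the axes are stable, the diagonals are stable only if $N$ is a box, and no other direction is. The rows of $N$ get shorter away from the axis, again by convexity and symmetry, and so do the diagonals of a box.
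\end{proof}

The \emph{vertices} of a droplet are the intersections of consecutive lines $u\cdot x=h_u(D)$. They, and the side lengths, are linear functions of the support numbers.

\begin{obs}\label{corner}
Suppose that $x$ is within distance $d$ of a droplet $D$, and that $u\cdot x\ge h_u(D)-d$ and $v\cdot x\ge h_v(D)-d$ for some non-parallel $u,v\in S$. Then $x$ is within distance $O(d)$ of a vertex of $D$.
\end{obs}

\begin{proof}
From the point of $D$ nearest to $x$, walk in direction $u$ to the boundary, and then along the boundary to side $u$, always increasing the height in direction $u$. This height increases at a rate bounded below, so the walk has length $O(d)$. Now walk along side $u$, increasing the height in direction $v$. We reach a vertex after a further distance $O(d)$.
\end{proof}

The next definition is our version of the rectangles process of~\cite{AL,Hol}. It matters that droplets are merged only when they really do infect a new site together, and not merely when they are close.

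\begin{defn}
Droplets $D_1,\dots,D_r$ \emph{merge at} a site $y\notin D_1\cup\dots\cup D_r$ if there are disjoint non-empty sets $X_i\subset D_i\cap(y+N)$ with $\sum_i|X_i|=\theta$. The result is $D=\<D_1\cup\dots\cup D_r\>$.

A single site \emph{builds} the droplet consisting of that site. If disjoint sets of sites build $D_1,\dots,D_r$, and these merge to give $D$, then the union of these sets builds $D$. We write $P(D)$ for the probability that some subset of $A$ builds $D$.
\end{defn}

A site outside a droplet has at most $\theta-1$ neighbours in it. Hence in any merge we have $2\le r\le\theta$ and $y\in D$, and so $\phi(D_i)<\phi(D)$.

\begin{lemma}\label{merge}
Suppose that $D_1,\dots,D_r$ merge to give $D$.
\begin{enumerate}
\item[$(a)$] For each $u\in S$, the union of the intervals $u\cdot D_i$ has no gap longer than $k_u$.
\item[$(b)$] $\phi(D)\le\sum_i\phi(D_i)+2(r-1)$.
\item[$(c)$] If $r=2$, $D_2$ is a single site, and $h_u(D)>h_u(D_1)$ for at most two $u\in S$, then $\phi(D)\le\phi(D_1)+2-\kappa$.
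\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $y=0$.

$(a)$ It suffices to prove this with $X_i$ in place of $D_i$. If it fails, then $\bigcup_i X_i$ misses all heights in $[-a,b]$, for some integers $a,b\ge1$ with $a+b=k_u-1$. Since $n_u$ is non-increasing, $\sum_{j>b}n_u(j)\le\sum_{1\le j\le a}n_u(j)$. So $\bigcup_iX_i$ has at most $\sum_{j\ge1}n_u(j)=\theta-1$ elements, a contradiction.

$(b)$ Let $w_u=h_u+h_{-u}$, and define the \emph{excess} of the pair $\pm u$ to be
$$e_u\;=\;\frac1{k_u}\Big(w_u\Big(\bigcup_iD_i\Big)-\sum_iw_u(D_i)\Big).$$
We must show that the excesses of the $|S|/2$ pairs sum to at most $2(r-1)$. Replacing $D_i$ by a non-empty subset cannot decrease an excess, so we replace $D_i$ by $X_i$. By the proof of $(a)$ we have $e_u\le r-1$, which settles the case $|S|=4$. For the triangular lattice $\phi(\<N\>)=3$, which settles $r=3$. If $r=2$, then one of the sets $\<X_i\>$ has size at least $1$, and again we are done.

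Now let $N$ be the box of range $\rho$. Then $\theta=2\rho^2+\rho+1$, and $k_u$ equals $\rho+1$ for the axes and $2\rho+1$ for the diagonals. Each excess is less than $2$, so we may assume that $r\le4$.

The two axis widths of a set of $s$ sites sum to at least $2\sqrt s-2$, and its two diagonal widths sum to at least $2\sqrt{2s-1}-2$. Both bounds are concave in $s$ and vanish at $s=1$. So the axis widths of the $X_i$ sum to at least $2\sqrt{\theta-3}-2\ge2\rho-2$, and the two axis excesses sum to at most $2$. This settles $r=4$. If $r=3$, the diagonal widths of the $X_i$ sum to an integer which is at least $2\sqrt{2\theta-5}-2>4\rho-3$. So the two diagonal excesses also sum to at most $2$.

Finally let $r=2$. We claim that the axis excesses sum to at most $1$, and so do the diagonal ones. Since $e_u\le1$, in each case we may assume that both excesses are positive. Thus $X_1$ and $X_2$ are separated in both directions, by gaps of lengths $\gamma,\gamma'\ge1$.

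For the diagonals, suppose that $\gamma+\gamma'\ge2\rho+2$. After a rotation, every point of $X_2$ is at least $\rho+1$ rows above every point of $X_1$. By $(a)$, the top row of $X_1$ and the bottom row of $X_2$ are exactly $\rho+1$ apart. Points in these rows realise both gaps, so each of the two rows contains just one point. Hence $\theta\le(\rho-1)(2\rho+1)+2$, which is false.

For the axes, suppose that $\gamma+\gamma'\ge\rho+2$. Then the $X_i$ lie in $a_i\times b_i$ rectangles of sites at opposite corners of the box, with $a_1+b_1+a_2+b_2\le3\rho+2$. Let $M(s)=s^2/4$ for $s\le2\rho$, and $M(s)=\rho(s-\rho)$ for $s\ge2\rho$. We claim that $|X_i|\le M(a_i+b_i)$. This follows from $|X_i|\le a_ib_i$ unless $a_i,b_i>\rho$. In that case the rectangle contains a $(2(a_i-\rho)-1)\times(2(b_i-\rho)-1)$ rectangle centred at $0$. As $0\notin D_i$, the set $X_i$ contains no pair $\pm x$. So it omits more than half of this smaller rectangle, and hence at least $(a_i-\rho)(b_i-\rho)$ sites, as required. Since $M$ is convex and increasing, we obtain $\theta\le M(2)+M(3\rho)=2\rho^2+1$, which is false.

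$(c)$ Choose $u\in S$ with $h_u(D_1)<0$. Since $|X_1|=\theta-1$, we have $X_1=\{x\in N:u\cdot x<0\}$. So side $u$ advances by at most $k_u$. For $v\in S\setminus\{\pm u\}$, the set $X_1$ contains one of $\pm v^\perp$. Hence $h_v(D_1)\ge0$ for every $v\neq u$, and side $v$ advances by at most $k_v-1$.
\end{proof}

By $(a)$ and induction, consecutive heights in direction $u$ of a set which builds a droplet differ by at most $k_u$.

We can now bound the probability of a small droplet, or \emph{seed}. The corresponding bound in~\cite{GHM} is obtained by counting all sets of the required cardinality, and this is the step which fails for octagons. We count merges instead.

\begin{lemma}\label{seeds}
There is a constant $C_0$ such that, with $\ell_0=1/(C_0\sqrt p)$, every droplet with $\phi(D)\le\ell_0$ satisfies
$$P(D)\;\le\;2p\,\big(C_0\sqrt p\,\big)^{\phi(D)}.$$
\end{lemma}

\begin{proof}
Let $R_0$ be a large constant. In a merge at $0$, call $D_i$ \emph{flat} if it has no vertex within distance $R_0$ of $0$. We claim that if $b$ of the droplets are flat, then
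\begin{equation}\label{flat}
\phi(D)\;\le\;\sum_i\phi(D_i)+2(r-1)-b.
\end{equation}
By Lemma~\ref{merge}$(b)$ we may assume that $b\ge1$. The boundary of each $D_i$ passes within distance $O(1)$ of $0$. So a side of each flat droplet contains a segment of length $R_0$ with its midpoint within distance $O(1)$ of $0$. Replace each $D_i$ by $X_i$, together with this segment if $D_i$ is flat.

If $b_u\ge1$ of the segments are not perpendicular to $u$, then their projections in direction $u$ all contain $[-cR_0,cR_0]$, and the projections of the remaining sets lie inside this interval. Hence $e_u\le-(b_u-1)$. If the segments are not all parallel, then every excess is at most $0$, and~\eqref{flat} holds because $b\le r\le2(r-1)$. If they are all parallel, then one excess is at most $r-1$ and each of the others is at most $-(b-1)$. This also gives~\eqref{flat}.

Let $z=1/\ell_0$. Let $\Sigma_j$ be the sum, over translation classes of droplets with $\phi(D)\le\ell_0$, of $z^{-\phi(D)}$ times the probability that $D$ is built by at most $j$ elements of $A$. Then $\Sigma_1=p$. Each class has $O(1)$ translates which can take part in a merge at $0$ without being flat, and $O(\ell_0)$ which can do so as a flat droplet. By~\eqref{flat} and the BK inequality,
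$$\Sigma_{j+1}\;\le\;p+\sum_{r=2}^\theta z^{-2(r-1)}\big(C(1+\ell_0z)\Sigma_j\big)^r\;=\;p+\sum_{r=2}^\theta\frac{(2C\Sigma_j)^r}{(C_0^2p)^{r-1}}.$$
If $C_0$ is large, it follows by induction that $\Sigma_j\le2p$ for every $j$.
\end{proof}

\section{The Wulff construction}\label{wulffsec}

We start with some facts about the functions $g=g_k$ and $m=m_k$, for fixed $k\ge2$. Let $\mu(t)=\log(1+1/t)$.

\begin{obs}\label{gobs}
We have $g'<0<g''$, and $z|g'(z)|\asymp(1+z)e^{-kz}$. Moreover $g(z)=\frac1k\log\frac1z+O(1)$ for $z\le1$, and $g(z)=O(e^{-z})$ for $z\ge1$. Finally,
$$m(t)\asymp\mu(t),\qquad -m'(t)\asymp\frac1{t(1+t)},\qquad\text{and}\qquad m(t)=\frac1{kt}+O\big(t^{-1-1/k}\big)\ \text{ for }t\ge1.$$
\end{obs}

\begin{proof}
Put $y=z-g(z)$. Summing the geometric series in~\eqref{gdef} gives
$$z=G(y)+\frac y2,\qquad g(z)=G(y)-\frac y2,\qquad\text{where}\quad G(y)=\log\frac{\sinh((k+1)y/2)}{\sinh(ky/2)}.$$
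Since $s/\sinh s$ is strictly decreasing in $|s|$, and $G''(0)=(2k+1)/12$, we have $G''>0$. Also $G'$ increases from $-1/2$ to $1/2$. So $g'=(2G'-1)/(2G'+1)$ increases from $-\infty$ to $0$, and $g''>0$.

With $\beta=e^{-g(z)}$ and $x=e^{-z}$, equation~\eqref{gdef} implies that $\beta^k(1-\beta)=x^k(1-x)$. By the inverse function theorem, $g(z)-\frac1k\log\frac1z$ is an analytic function of $z^{1/k}$ near $z=0$. Similarly $e^{kz}g(z)$ is an analytic function of $x$ near $x=0$, where it equals $1$. All of the estimates follow.
\end{proof}

Fubini's theorem gives two identities which underlie this section:
\begin{equation}\label{layer}
g(z)=\int_0^\infty\big(m(t)-z\big)_+\,dt\qquad\text{and}\qquad\int_{\{t\,:\,m(t)\ge z\}}m(t)\,dt=g(z)+z|g'(z)|.
\end{equation}
The probabilistic meaning of $g$ is as follows; compare~\cite{BM,GH,HLR}.

\begin{lemma}\label{gaps}
Let cells $1,\dots,J$ be independently empty with probabilities $e^{-z_1},\dots,e^{-z_J}$, and let $V$ be the sum of the total variations of the sequences $(z_i)$ and $(\log z_i)$. The probability that there is no $k$-gap, that is, no $k$ consecutive empty cells, lies between
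$$\exp\Big(-\sum_{i\le J}g(z_i)-O(V)\Big)\qquad\text{and}\qquad\exp\Big(-\sum_{i\le J-k+1}g(z_i)+O(V)\Big).$$
If we also require cell $J$ to be occupied, then the upper bound holds with the sum over all $i\le J$.
\end{lemma}

\begin{proof}
Let $\pi_i(a)$ be the $a$-th term of~\eqref{gdef} at $z=z_{i+1}$, so that $\pi_i$ is a probability distribution on $\{1,\dots,k\}$. The probability that the first occupied cell after $i$ is $i+a$ equals $\pi_i(a)\exp\big(-\sum_{i<j\le i+a}g(z_j)+O(V')\big)$, where $V'$ is the part of $V$ coming from these $a$ cells. Consider the Markov chain which starts at $0$ and jumps from $i$ to $i+a$ with probability $\pi_i(a)$. For the first claim, sum over its trajectories, stopped when they first exceed $J-k$. For the second, sum over those which hit $J$.
\end{proof}

For a droplet $D$ and $t>0$, define the weighted perimeter
$$\sigma_t(D)\;=\;\sum_{u\in S}m_u(t)h_u(D).$$
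This is twice the mixed area of $D$ and $Z_t$. In particular $\sigma_t(Z_t)=2|Z_t|$. We need the following classical result; see~\cite[Section~7.2]{Sch}.

\begin{Mink}
$\sigma_t(D)^2\ge4|D||Z_t|$. If $|D|>0$, then equality holds only if $D$ and $Z_t$ are homothetic.
\end{Mink}

It implies that
\begin{equation}\label{small}
|D|\le\sigma_t(D)/2\qquad\text{whenever}\qquad\sigma_t(D)\le2|Z_t|.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{wulff}]
By~\eqref{layer}, the cost of the path is $\int_0^\infty I(t)\,dt$, where
$$I(t)\;=\;\int\sum_{u\in S}\big(m_u(t)-a_u\big)_+\,dh_u.$$
By~\eqref{area}, $I(t)\ge\sigma_t(D)-|D|$ for every droplet $D$ on the path. Choose $D$ with $\sigma_t(D)=2|Z_t|$. Then~\eqref{small} gives $I(t)\ge|Z_t|$, and equality forces $D$ to be a translate of $Z_t$. This proves the inequality. It also proves the last claim for almost every $t$, and hence for every $t$ by continuity.

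On the path of Wulff shapes, the numbers $m_u(t)-a_u$ are all positive before we reach $Z_t$ and all negative afterwards. So in this case $I(t)=\sigma_t(Z_t)-|Z_t|=|Z_t|$.
\end{proof}

We now turn this argument into a potential. Define
$$F_t(D)\;=\;\min\Big\{|Z_t|,\ \max\big\{\sigma_t(D)-|D|,\ \sigma_t(D)/2\big\}\Big\}.$$
Say that $D$ is \emph{$t$-saturated} if $F_t(D)=|Z_t|$. Since $\sigma_t(D)\asymp\mu(t)\phi(D)$ and $|Z_t|\asymp\mu(t)^2$,
\begin{equation}\label{sat}
D\text{ is $t$-saturated whenever }\mu(t)\le c\,\phi(D).
\end{equation}
If $D$ is not $t$-saturated then $\sigma_t(D)<2|Z_t|$, and so $F_t(D)=\sigma_t(D)-|D|$ by~\eqref{small}.

\begin{lemma}\label{subadd}
If the droplets $D_1$ and $D_2$ intersect, then $F_t(\<D_1\cup D_2\>)\le F_t(D_1)+F_t(D_2)$.
\end{lemma}

\begin{proof}
We may assume that neither $D_i$ is $t$-saturated. Let $D=\<D_1\cup D_2\>$ and $D'=D_1\cap D_2$. Then
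$$\sigma_t(D)+\sigma_t(D')\le\sigma_t(D_1)+\sigma_t(D_2)\qquad\text{and}\qquad|D|+|D'|\ge|D_1|+|D_2|.$$
Also $\sigma_t(D')\ge|D'|$, by~\eqref{small}. So both $\sigma_t(D)-|D|$ and $\sigma_t(D)/2$ are at most $F_t(D_1)+F_t(D_2)$.
\end{proof}

Set $\ell_*=\ell_0/(8\theta)$. We choose, in this order, a large constant $C_1$, a small constant $\eps$ and a large constant $B$. \emph{Implicit constants do not depend on $B$ unless we write $O_B$.} Let $T=C_1/\sqrt p$. Let $\omega(t)$ equal $1$ for $t\le T/B^2$, equal $1/2$ for $T/B^2<t\le T$, and equal $0$ for $t>T$. Define
$$\Psi(D)\;=\;\frac1q\int_0^\infty\omega(t)F_t(qD)\,dt\qquad\text{and}\qquad\zeta(\ell)\;=\;\eps\max\big\{q\ell,\,B\sqrt p\,\big\}.$$
The stretch on which $\omega=1/2$ makes $\Psi$ small enough on seeds, while keeping it strictly subadditive down to size $\ell_*$.

\begin{lemma}\label{Psi}
The potential $\Psi$ has the following properties.
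\begin{enumerate}
\item[$(a)$] Along any path of droplets of size at least $\ell\ge0$,
$$d\Psi\;\le\;\sum_{u\in S}g_u\big(\max\{qa_u,\zeta(\ell)\}\big)\,dh_u.$$
\item[$(b)$] If $\phi(D)\ge\ell_*$ then $\Psi(D)\ge c\min\{\phi(D),1/p\}$. If $\phi(D)\ge L$ then
$$\Psi(D)\ge 2\lambda/p-O_B\big(p^{-1/2}\big).$$
\item[$(c)$] If $D_1,\dots,D_r$ merge to give $D$, and $\phi(D_1)\ge\phi(D_2)\ge\ell_*$, then
$$\Psi(D)\;\le\;\sum_i\Psi(D_i)-c\min\{\phi(D_2),1/p\}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
$(a)$ By~\eqref{area}, $d\Psi\le\sum_u\gamma_u\,dh_u$, where $\gamma_u$ is the integral of $\omega(t)(m_u(t)-qa_u)_+$ over those $t$ for which $qD$ is not $t$-saturated. We bound $\gamma_u$ in three ways.

First, $\gamma_u\le g_u(qa_u)$ by~\eqref{layer}. Next, by~\eqref{sat}, only those $t$ with $m_u(t)\ge z:=cq\ell$ contribute. So $\gamma_u\le g_u(z)+z|g_u'(z)|$. This is at most $g_u(\eps q\ell)$ if $\eps$ is small, because $y|g_u'(y)|\ge cz|g_u'(z)|$ for all $y\le z$. Finally,
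$$\gamma_u\;\le\;\int_0^\infty\omega(t)m_u(t)\,dt\;=\;\frac1{k_u}\log\frac TB+O(1)\;\le\;g_u\big(\eps B\sqrt p\,\big).$$

$(b)$ Let $\ell\ge\ell_*$ and $t_\ell=C/\min\{q\ell,1\}$. Then $t_\ell\le T/2$ if $C_1$ is large. By~\eqref{sat}, $qD$ is $t$-saturated whenever $\phi(D)\ge\ell$ and $t\ge t_\ell$. Since $|Z_t|\asymp t^{-2}$ for $t\ge1$,
\begin{equation}\label{gain}
\frac1q\int_{t_\ell}^T\omega(t)|Z_t|\,dt\;\ge\;c\min\{\ell,1/p\},
\end{equation}
which gives the first claim. If $\phi(D)\ge L$, then $qD$ is $t$-saturated for all $t\ge p$. The integral of $|Z_t|$ outside $[p,T/B^2]$ is $O_B(\sqrt p)$, and the second claim follows.

$(c)$ Let the merge take place at $y$, and let $D_i'=\<D_i\cup\{y\}\>$. By $(a)$, $\Psi(D_i')\le\Psi(D_i)+O(\log(1/p))$. By Lemma~\ref{subadd}, $F_t(qD)\le\sum_iF_t(qD_i')$ for every $t$. If $t\ge t_\ell$, where $\ell=\phi(D_2)$, then the left side is at most $|Z_t|$ and the right side is at least $2|Z_t|$. Now apply~\eqref{gain}, noting that $\ell_*$ is much larger than $\log(1/p)$.
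\end{proof}

\section{Growth by small pieces}\label{growsec}

Let $D\subset D'$ be droplets with integer support numbers. Let $\G(D,D')$ be the increasing event that there is a sequence $D=D_0\subset D_1\subset\dots\subset D_J=D'$ with the following two properties.
\begin{itemize}
\item Each $D_j$ is obtained by merging $D_{j-1}$ with some droplets of size at most $\ell_*$. We call these the \emph{pieces} of step $j$.
\item All of the pieces, over all steps, are built by pairwise disjoint subsets of $A$. We say that the elements of these subsets are \emph{used} in the corresponding step.
\end{itemize}

We shall bound the probability of this event with an error of $O(\eta(\ell))$ per unit of growth at size $\ell$. Here, writing $\zeta=\zeta(\ell)$ and $\xi=\sqrt p/\zeta\le1/(\eps B)$,
$$\eta(\ell)\;=\;\begin{cases}\xi\,(\zeta+\xi)^{\kappa/2}&\text{if }q\ell\le1,\\[2pt] \sqrt p\,(q\ell)^{-2}&\text{if }q\ell>1.\end{cases}$$

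\begin{prop}\label{stage}
Let $\ell_0/4\le\ell\le\phi(D)\le\phi(D')\le4\ell\le2\theta L$, and let $\Delta=\phi(D')-\phi(D)$. Then
$$\Pr_p\big(\G(D,D')\big)\;\le\;\exp\Big(\Psi(D)-\Psi(D')+O\big(\eta(\ell)\Delta+\log(1/p)\big)\Big).$$
\end{prop}

\begin{proof}
Write $\eta=\eta(\ell)\le1$ and $\delta=\lceil1/\eta\rceil$. Given a sequence as above, interpolate the support numbers linearly to obtain a path $D(\tau)$ from $D$ to $D'$, parametrised by size. Its \emph{skeleton} is the list of the integers $\lfloor h_u(D(\tau))/\delta\rfloor$, for $u\in S$ and $\tau\in\phi(D)+\delta\ZZ$. There are $e^{O(\eta\Delta+1)}$ skeletons, so we may fix one.

Fix also one path $R(\tau)$ from $D$ to $D'$ with this skeleton, the \emph{reference path}. The support numbers and vertices of $D(\tau)$ are within $O(\delta)$ of those of $R(\tau)$, for every $\tau$. Let $X$ be the set of sites within distance $C_2\delta$ of a vertex of some $R(\tau)$, where $C_2$ is a large constant. Then $|X|=O(\delta\Delta+\delta^2)$, so
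\begin{equation}\label{X}
\eta^2|X|\;=\;O(\eta\Delta+1).
\end{equation}

\smallskip
\noindent\textbf{Strips.} For $u\in S$ and an integer $h\in(h_u(D),h_u(D')]$, consider side $u$ of the reference path at the first time that $h_u=h$. Let $a(u,h)$ be the value of $a_u$ at this time, and let the \emph{strip} $\Gamma(u,h)$ be the set of sites on this side which are not in $X$. The strips partition the sites of $D'\setminus(D\cup X)$, and $|\Gamma(u,h)|\le a(u,h)$. A strip is \emph{occupied} if it meets $A$.

Put $z(u,h)=\max\{qa(u,h),\zeta\}$. The support numbers are monotone along the path, so $a(u,\cdot)$ has total variation $O(\ell)$. As $\zeta\ge\eps q\ell$, the total variations of $\log z(u,\cdot)$ and $g_u(z(u,\cdot))$ are $O(1)$, and that of $z(u,\cdot)$ is $O(\log(1/p))$. The same holds for real $h$. So we may replace the integral in Lemma~\ref{Psi}$(a)$ by a sum, and obtain
\begin{equation}\label{U}
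U\;:=\;\sum_{u,h}g_u\big(z(u,h)\big)\;\ge\;\Psi(D')-\Psi(D)-O(1).
\end{equation}
By~\eqref{X} and~\eqref{U}, it is enough to bound the probability for our fixed skeleton by
\begin{equation}\label{goal}
\exp\big(-U+O(\eta^2|X|+\log(1/p))\big).
\end{equation}
When applying Lemma~\ref{gaps} below, we may suppose by monotonicity that $\Gamma(u,h)$ is empty with probability $e^{-z(u,h)}$.

Say that a site $x$ used in step $j$ \emph{sticks out} in direction $u$ if $u\cdot x>h_u(D_{j-1})$.

\smallskip
\noindent\textbf{Claim.} If $x\notin X$ sticks out in direction $u$ and in no other, then $x\in\Gamma(u,u\cdot x)$.

\smallskip
Indeed, $x$ enters $D(\tau)$ through side $u$, at some time $\tau_1$. It enters $R(\tau)$ through the side $v$ to whose strip it belongs, at some time $\tau_2$. We have $v\neq-u$, since $u\cdot x>h_u(D)$ and $v\cdot x>h_v(D)$. At time $\min\{\tau_1,\tau_2\}$ the site $x$ lies in one of the two droplets, and within distance $O(\delta)$ of the supporting lines of that droplet in both directions $u$ and $v$. If $v\neq u$, then Observation~\ref{corner} gives $x\in X$. This proves the claim.

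\smallskip
Recall also the following consequence of Lemma~\ref{merge}$(a)$. If a step moves side $u$ from height $h$ to height $h'>h$, then one can get from $h$ to $h'$ by jumps of length at most $k_u$, landing only on heights of sites used in that step.

\medskip
\noindent\textbf{Case 1}: $q\ell>1$.

\smallskip
Here $\ell_*\le\delta$. By Observation~\ref{corner}, every used site which sticks out in two directions lies in $X$. Condition on $A\cap X$, and let $M=|A\cap X|$. For each $u$, delete the heights of these $M$ sites from $(h_u(D),h_u(D')]$. At most $M+1$ intervals remain, and by the claim none of them contains a $k_u$-gap of strips. The strips are disjoint from each other and from $X$, and $g_u(\zeta)=O(e^{-\zeta})$. So, by Lemma~\ref{gaps}, the conditional probability is at most
$$\exp\big(-U+Ce^{-\zeta}M+O(\log(1/p))\big).$$
The expectation of $\exp(Ce^{-\zeta}M)$ is $\exp(O(pe^{-\zeta}|X|))$. Since $pe^{-\zeta}=O(\eta^2)$, this proves~\eqref{goal}.

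\medskip
\noindent\textbf{Case 2}: $q\ell\le1$.

\smallskip
Consider a step with $r-1$ pieces, of total size $s$. Call it \emph{exceptional} if some piece comes within distance $C_3(1+s)$ of $X$, where $C_3$ is a large constant. By Observation~\ref{corner}, a site used in any other step lies outside $X$ and sticks out in at most one direction, so the claim applies to it.

The \emph{record} of an exceptional step $j$ consists of its pieces $Q_1,\dots,Q_{r-1}$ and the intervals $J_u=(h_u(D_{j-1}),h_u(D_j)]$. Different steps have different records. If $J_u$ is non-empty, then its upper end is determined by the pieces. By Lemma~\ref{merge}$(b)$, $\sum_u|J_u|/k_u\le s+2(r-1)$. Hence there are at most $C(1+s)^{C}|X|$ possible records with a given value of $s$. By Lemma~\ref{seeds}, the \emph{weight} of a record, defined by the left side below, satisfies
\begin{equation}\label{weight}
\prod_iP(Q_i)\prod_{u\in S}e^{|J_u|g_u(\zeta)}\;\le\;C^{1+s}\,p^{\,r-1+s/2}\,\zeta^{-\sum_u|J_u|/k_u}\;\le\;C^{1+s}\xi^{2(r-1)+s}.
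\end{equation}

Fix the set of records, and for each $u$ delete the recorded intervals from $(h_u(D),h_u(D')]$. In each remaining interval the strips have no $k_u$-gap, and the last strip is occupied. This is witnessed by sites used in non-exceptional steps, so it occurs disjointly from the building of the recorded pieces. By the BK inequality and Lemma~\ref{gaps}, the probability of all this is at most $\exp(-U+O(\log(1/p)))$ times the product of the weights. It remains to show that the sum of this product, over all possible sets of records, is $\exp(O(\eta^2|X|+1))$.

Call a record \emph{sharp} if its only piece is a single site and at least three of its intervals are non-empty. By~\eqref{weight} and Lemma~\ref{merge}$(c)$, any other record whose only piece is a single site has weight $O(\xi^2\zeta^\kappa)$. All remaining records have $r\ge3$ or $s\ge\kappa$. Since $\xi$ is small, and $s$ is a multiple of a fixed rational number, summing~\eqref{weight} shows that the total weight of the possible non-sharp records is
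\begin{equation}\label{total}
O\big(\xi^2(\zeta^\kappa+\xi^\kappa)|X|\big)\;=\;O\big(\eta^2|X|\big).
\end{equation}

Now let step $j$ have a sharp record, with site $x$. The directions in which $x$ sticks out lie in an open half-plane. Choose three of them, $u_1,u_2,u_3$, with $u_2$ a positive combination of the other two. Every point $x'$ on side $u_2$ of $D_{j-1}$ satisfies $u_i\cdot x'<u_i\cdot x$ for $i=1,3$, and $u_2\cdot x'\ge u_2\cdot x-O(1)$. So the whole of this side lies within distance $O(1)$ of $x$, and hence of $X$. This side contains a vertex either of $D$ or of a piece from an earlier step, and that step must then be exceptional.

Thus every sharp record has a \emph{parent}, which is $D$ or an earlier record, and each parent has $O(1)$ possible sharp children, each of weight $O(\xi^2)$. Let $\Phi_i$ be the largest total weight of the possible trees of sharp descendants, of depth at most $i$, of a single parent. Then $\Phi_0=1$ and $\Phi_{i+1}\le\exp(C\xi^2\Phi_i)$. So $\Phi_i\le2$ for all $i$ if $B$ is large. The sum over all sets of records is therefore at most $2\prod(1+2w)$, where $w$ runs over the weights of the possible non-sharp records. By~\eqref{total}, this proves~\eqref{goal}.
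\end{proof}

\section{The proof of Theorem~\ref{main}}\label{proofsec}

\subsection*{The lower bound}
Let $K$ be a large constant, independent of $B$, and set $E(x)=K\int_0^x\eta(\ell)\,d\ell$. It follows directly from the definition of $\eta$ that $\eta(\ell)\asymp\eta(\ell')$ when $\ell\le\ell'\le4\ell$, that
\begin{equation}\label{Ebound}
E(x)\;\le\;CK\min\big\{x/B,\;p^{-1/2}\big\},
\end{equation}
and, since $\zeta+\xi\ge p^{1/4}$, that $\ell\,\eta(\ell)\ge p^{-1/4}$ for $\ell_0/4\le\ell\le2\theta L$.

\begin{prop}\label{bound}
Every droplet with $\phi(D)\le2\theta L$ satisfies
$$P(D)\;\le\;\exp\big(-\Psi(D)+E(\phi(D))\big).$$
\end{prop}

\begin{proof}
We need only consider droplets with integer support numbers, and we use induction on the size. Applying Lemma~\ref{Psi}$(a)$ to a path from a point to $D$ gives
$$\Psi(D)\;\le\;\phi(D)\Big(\log\frac1{B\sqrt p}+O(1)\Big).$$
So if $B$ is large, then the case $\phi(D)\le\ell_0$ follows from Lemma~\ref{seeds}.

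Now let $\phi(D)=4\ell>\ell_0$, and suppose that a subset of $A$ builds $D$. Starting from $D$, repeatedly undo the last merge and pass to the largest of the droplets which took part in it. Stop on reaching a droplet $D_0$ such that either
\begin{enumerate}
\item[$(i)$] $\phi(D_0)\le2\ell$, or
\item[$(ii)$] $D_0$ was formed by merging $D_1,\dots,D_r$, listed in decreasing order of size, with $\phi(D_2)>\ell_*$.
\end{enumerate}
By Lemma~\ref{merge}$(b)$, each move reduces the size by at most $\theta(\ell_*+2)\le\ell$. So $\phi(D_0)\ge\ell$. The event $\G(D_0,D)$ occurs disjointly from the building of $D_0$. There are $p^{-O(1)}$ choices for the droplets named in $(i)$ or $(ii)$. If $K$ is large, then Proposition~\ref{stage} gives
$$\Pr_p\big(\G(D_0,D)\big)\;\le\;p^{-O(1)}\exp\Big(\Psi(D_0)-\Psi(D)+\tfrac12\big(E(\phi(D))-E(\phi(D_0))\big)\Big).$$

We now apply the BK inequality and the induction hypothesis, and divide by the claimed bound. The total contribution of $(i)$ is at most
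$$p^{-O(1)}\exp\Big(-\tfrac12\big(E(4\ell)-E(2\ell)\big)\Big)\;\le\;p^{-O(1)}\exp\big(-cp^{-1/4}\big)\;\le\;\frac12.$$
In $(ii)$ we have $\phi(D_1)\le\phi(D_0)$. So, by Lemma~\ref{Psi}$(c)$, each choice of droplets contributes at most
$$p^{-O(1)}\exp\Big(\theta E(\phi(D_2))-c\min\{\phi(D_2),1/p\}\Big).$$
By~\eqref{Ebound}, this is at most $p^{-O(1)}e^{-c\ell_*/2}$ if $B$ is large. Hence the total contribution of $(ii)$ is also at most $1/2$.
\end{proof}

The constant $B$ is now fixed.

\begin{proof}[Proof of the lower bound in Theorem~\ref{main}]
Let $p=\lambda/\log n-C'(\log n)^{-3/2}$, where $C'$ is large. Start with the elements of $A\subset\ZZ_n^2$, regarded as droplets. As long as some site outside all of the current droplets has $\theta$ neighbours in their union, assign each of these $\theta$ neighbours to a droplet containing it, and merge those droplets. Stop if a droplet of size at least $L$ appears. All of the droplets have size at most $2\theta L$, which is much smaller than $n$, so we may treat them as subsets of the plane.

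By Proposition~\ref{bound}, Lemma~\ref{Psi}$(b)$ and~\eqref{Ebound}, a droplet of size at least $L$ appears with probability at most
$$n^2p^{-O(1)}\exp\Big(-\frac{2\lambda}p+\frac{C}{\sqrt p}\Big).$$
This tends to $0$ if $C'$ is large, because $2\lambda/p\ge2\log n+(2C'/\lambda)\sqrt{\log n}$.

Otherwise the process ends with droplets whose union contains every site that is ever infected. If $A$ percolates, then the origin lies in a droplet of size less than $L$ which is built by a subset of $A$. The expected number of such droplets is $O(p)$ for sizes up to $\ell_0$, by Lemma~\ref{seeds}. For the larger sizes it is at most $p^{-O(1)}e^{-c\ell_0}$, by Proposition~\ref{bound}, Lemma~\ref{Psi}$(b)$ and~\eqref{Ebound}. So $\Pr_p(A\text{ percolates})\to0$.
\end{proof}

\subsection*{The upper bound}
A droplet which is built need not be fully infected, so we now need a mechanism for real growth. Let $R$ be a large constant, and let $K_0$ be the Minkowski sum of the segments $[0,Rx]$ over $x\in N$. A \emph{rounded droplet} is a set $Q=D+K_0$, where $D$ is a droplet. It has two sides parallel to each element of $N$ and no others, and every side has length at least $R$. The \emph{middle} of a side is the part at distance at least $R/3$ from both ends.

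\begin{lemma}\label{grow}
Let $D_\tau$ be a path, let $Q_\tau=D_\tau+K_0$, and suppose that all sites of the first $Q_\tau$ are infected. Suppose also that whenever $h_u(Q_\tau)$ reaches a new integer $h$, with $u\in S$, some site in the middle of side $u$ either belongs to $A$ or has a neighbour in $A$ of height at least $h$. Then all sites of every $Q_\tau$ are eventually infected.
\end{lemma}

\begin{proof}
Consider a time at which $Q=Q_\tau$ acquires new sites. By induction, the sites in its interior are infected. Take a side which lies on a lattice line, with primitive outer normal $u$, and let $N_u=\{x\in N:u\cdot x<0\}$. If $y$ is in the middle of this side, then $y+N_u$ lies in the interior of $Q$. If $u\notin S$ then $|N_u|\ge\theta$, so $y$ becomes infected. If $u\in S$ then $|N_u|=\theta-1$. In this case one site of the middle is infected, either by hypothesis or because the side was already on this line, and the infection spreads along the middle since $\pm u^\perp\in N$.

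Let $u'$ be the normal of an adjacent side. No element of $N$ is orthogonal to a direction strictly between $u$ and $u'$, so $u'\cdot x\le0$ for all $x\in N_u$. Hence $y+N_u$ lies in the interior of $Q$ for every site $y$ of the side other than its ends. Working outwards from the middle, each such site has at least $|N|/2\ge\theta$ infected neighbours when its turn comes. Finally, a site at a vertex has $|N|/2$ neighbours in $Q$, and these are now all infected.
\end{proof}

Let $W_\tau$ be the dilated Wulff shape $q^{-1}Z_t$, parametrised by its size $\tau$, and let $Q_\tau=W_\tau+K_0$. By Observation~\ref{gobs}, we have $a_u(W_\tau)\asymp\tau$ and $dh_u/d\tau\asymp1$ for every $u\in S$.

\begin{prop}\label{fill}
With probability at least $\exp(-2\lambda/p+c/\sqrt p)$, the set $A\cap Q_{2L}$ infects every site of $Q_L$.
\end{prop}

\begin{proof}
Let $R_1$ be a constant much larger than $R$, let $\tau_0$ be a much larger constant still, and consider $\tau_0\le\tau\le2L$. For $u\in S$ and each integer $h>h_u(Q_{\tau_0})$ reached by $h_u(Q_\tau)$, the strip $\Gamma(u,h)$ now consists of those sites on side $u$, at the time when $h_u=h$, which are at distance at least $R_1$ from its ends. These strips are disjoint.

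Let $\E_\emptyset$ be the event that all sites of $Q_{\tau_0}$ belong to $A$ and that, for each $u$, the strips in direction $u$ have no $k_u$-gap. The set $N$ has an element at each height $1,\dots,k_u-1$, and the vertices of $Q_\tau$ move at bounded speed. So on $\E_\emptyset$ the hypothesis of Lemma~\ref{grow} holds up to $\tau=L$. A strip reached at time $\tau$ has $a_u(W_\tau)+O(1)$ sites, and $z|g_u'(z)|=O(1)$. So the rounding errors, and the variation $V$ in Lemma~\ref{gaps}, total $O(\log(1/p))$. By that lemma and Theorem~\ref{wulff},
\begin{equation}\label{first}
\Pr_p(\E_\emptyset)\;\ge\;\exp\big(-2\lambda/q-O(\log(1/p))\big).
\end{equation}

We gain the second term by allowing detours. Fix two consecutive directions $u,v\in S$, let $\delta=\lceil p^{-1/2}\rceil$, and let $M$ be a large constant. Consider the part of the path with $1\le t\le2$. Here all strips have $\Theta(1/p)$ sites, so the probability that a strip is occupied is bounded away from $0$ and $1$. Among the heights reached by side $u$ in this part, choose $\lfloor c/\sqrt p\rfloor$ blocks of $\delta$ consecutive integers, at mutual distance at least $M^2\delta$. Let $H$ be any set containing at most one height from each block, and no other heights.

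For each $h\in H$ we modify the path as follows. When $h_u(Q_\tau)=h-1/2$, increase $h_v(W_\tau)$ continuously by $\delta$, keeping the other support numbers of $W_\tau$ fixed. Then let the other sides resume, while side $v$ waits until the original path catches up with it. This takes time $O(\delta)$, so different detours do not overlap. Whenever a stable side other than $v$ reaches a new height, it contains the corresponding side of the original path. Moreover, when side $u$ reaches height $h$ it has been lengthened by $\Theta(\delta)$ at the end nearest to side $v$. Let $Y_h$ be the set of sites in the middle third of the added segment.

For each $h\in H$, delete from the strips in direction $v$ all sites within distance $M\delta$ of the two ends of side $v$ at the start of the detour. The sites which remain can be used in Lemma~\ref{grow} while side $v$ is pushed forward. The sets $Y_h$ are now disjoint from all strips. Indeed, the only strips that come near $Y_h$ are in directions $u$ and $v$. The former miss it by construction, and the latter because of the deletion.

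Let $\E_H$ be defined in the same way as $\E_\emptyset$, using the shortened strips, except that for each $h\in H$ we require one $k_u$-gap:
\begin{itemize}
\item the strips $\Gamma(u,h),\dots,\Gamma(u,h+k_u-1)$ are empty, and
\item the sets $\Gamma(u,h-1)$, $\Gamma(u,h+k_u)$ and $Y_h$ are occupied.
\end{itemize}
On $\E_H$, Lemma~\ref{grow} applies to the modified path. Side $u$ uses $Y_h$ at height $h$, and it uses $\Gamma(u,h+k_u)$ at the next $k_u$ heights. The events $\E_H$ are disjoint, since $H$ can be read off from the $k_u$-gaps in direction $u$.

Let us compare $\Pr_p(\E_H)$ with $\Pr_p(\E_\emptyset)$, one element of $H$ at a time. Prescribing the states of $k_u+2$ strips costs a constant factor, and creates no other gap because the first and last of them are occupied. The set $Y_h$ is occupied with probability at least $cp\delta$. The deletion multiplies the occupation probabilities of $O(\delta)$ strips by $1-O(p\delta)$ each. So it multiplies the probability of any increasing event of these strips by at least $(1-O(p\delta))^{O(\delta)}\ge c$. Thus $\Pr_p(\E_H)\ge(cp\delta)^{|H|}\Pr_p(\E_\emptyset)$, and
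$$\sum_H\Pr_p(\E_H)\;\ge\;\big(1+cp\delta^2\big)^{\lfloor c/\sqrt p\rfloor}\,\Pr_p(\E_\emptyset).$$
Since $p\delta^2\ge1$, the proposition follows from~\eqref{first}.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{main}]
Let $p=\lambda/\log n-c'(\log n)^{-3/2}$, where $c'>0$ is small. If $C_L$ is large then, with probability at least $1/2$, the set $A$ meets every run of $cL$ consecutive sites of $Q_{p^{-3}}$ on a line perpendicular to a stable direction. By Proposition~\ref{fill}, Harris's inequality and Lemma~\ref{grow}, the set $A\cap Q_{p^{-3}}$ therefore infects all of $Q_{p^{-3}}$ with probability at least $\frac12\exp(-2\lambda/p+c/\sqrt p)$.

The torus contains $cn^2p^6$ disjoint translates of $Q_{p^{-3}}$, and
$$2\lambda/p\;=\;2\log n+\big(2c'/\lambda+o(1)\big)\sqrt{\log n}.$$
So if $c'$ is small, then with high probability one of these translates is fully infected. Also, since $\log n=O(1/p)$, with high probability $A$ meets every run of $cp^{-3}$ consecutive sites of the torus in each of the relevant directions. Applying Lemma~\ref{grow} to the periodic extension of $A$, we conclude that $A$ percolates with high probability.
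\end{proof}

\section{Extensions and open questions}\label{Qsec}

Apart from $N=-N$ and $|S|\ge4$, the proof of Theorem~\ref{main} used only the first two sentences of Observation~\ref{Nobs} and the inequality in Lemma~\ref{merge}$(b)$. For any given $N$ these conditions can be checked by a finite computation, and the last of them follows from the others when $|S|=4$. The constant $2$ in Lemma~\ref{merge}$(b)$ is what ties seeds to the scale $p^{-1/2}$. If a droplet could really gain more than two units of size per site by using sites in prescribed positions, then we would expect a larger second term.

\begin{prob}
Determine the order of the second term for every symmetric neighbourhood with $|S|\ge4$.
\end{prob}

We have not determined the constant in the second term. For the nearest-neighbour and Frob\"ose rules this question is treated in~\cite{HT}. Theorem~\ref{wulff} identifies the path around which one should expand in general.

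\begin{prob}
Show that $(\log n)^{3/2}\big(\lambda/\log n-p_c(\ZZ_n^2,N)\big)$ converges for every standard $N$, and find the limit.
\end{prob}

We have also considered only the smallest critical threshold. For larger thresholds a side needs a cluster of infected sites in order to advance, and the functions $g_u$ are replaced by the less explicit functions constructed in~\cite{DCH}. We expect a formula like~\eqref{lambda} to give the sharp threshold there too, but we have not proved this.

Finally, Minkowski's inequality holds in every dimension, where the natural analogue of $Z_t$ is the polytope with facet areas $m_u(t)$. In the plane these shapes are nested, which is why a single path can cross all of the barriers optimally. We do not know what should replace this path when they fail to be nested.

\begin{prob}
Find the analogue of Theorem~\ref{wulff} in three or more dimensions.
\end{prob}

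\begin{thebibliography}{99}

\bibitem{AL} M. Aizenman and J.L. Lebowitz, Metastability effects in bootstrap percolation, \emph{J. Phys. A} \textbf{21} (1988), 3801--3813.

\bibitem{vBK} J. van den Berg and H. Kesten, Inequalities with applications to percolation and reliability, \emph{J. Appl. Probab.} \textbf{22} (1985), 556--569.

\bibitem{BDMS} B. Bollob\'as, H. Duminil-Copin, R. Morris and P. Smith, Universality for two-dimensional critical cellular automata, \emph{Proc. Lond. Math. Soc.} \textbf{126} (2023), 620--703.

\bibitem{BSU} B. Bollob\'as, P. Smith and A. Uzzell, Monotone cellular automata in a random environment, \emph{Combin. Probab. Comput.} \textbf{24} (2015), 687--722.

\bibitem{BM} K. Bringmann and K. Mahlburg, Improved bounds on metastability thresholds and probabilities for generalized bootstrap percolation, \emph{Trans. Amer. Math. Soc.} \textbf{364} (2012), 3829--3859.

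\bibitem{CLR} J. Chalupa, P.L. Leath and G.R. Reich, Bootstrap percolation on a Bethe lattice, \emph{J. Phys. C} \textbf{12} (1979), L31--L35.

\bibitem{DCH} H. Duminil-Copin and I. Hartarsky, Sharp metastability transition for two-dimensional bootstrap percolation with symmetric isotropic threshold rules, arXiv:2303.13920.

\bibitem{GG} J. Gravner and D. Griffeath, First passage times for threshold growth dynamics on $\ZZ^2$, \emph{Ann. Probab.} \textbf{24} (1996), 1752--1778.

\bibitem{GH} J. Gravner and A.E. Holroyd, Slow convergence in bootstrap percolation, \emph{Ann. Appl. Probab.} \textbf{18} (2008), 909--928.

\bibitem{GHM} J. Gravner, A.E. Holroyd and R. Morris, A sharper threshold for bootstrap percolation in two dimensions, \emph{Probab. Theory Related Fields} \textbf{153} (2012), 1--23.

\bibitem{Har} T.E. Harris, A lower bound for the critical probability in a certain percolation process, \emph{Proc. Cambridge Philos. Soc.} \textbf{56} (1960), 13--20.

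\bibitem{HMT} I. Hartarsky, C. Maura and A. Teixeira, Locality for modified two-neighbour bootstrap percolation, arXiv:2612.27602.

\bibitem{HM} I. Hartarsky and R. Morris, The second term for two-neighbour bootstrap percolation in two dimensions, \emph{Trans. Amer. Math. Soc.} \textbf{372} (2019), 6465--6505.

\bibitem{HT} I. Hartarsky and A. Teixeira, Bootstrap percolation is local, arXiv:2404.07903.

\bibitem{Hol} A.E. Holroyd, Sharp metastability threshold for two-dimensional bootstrap percolation, \emph{Probab. Theory Related Fields} \textbf{125} (2003), 195--224.

\bibitem{HLR} A.E. Holroyd, T.M. Liggett and D. Romik, Integrals, partitions, and cellular automata, \emph{Trans. Amer. Math. Soc.} \textbf{356} (2004), 3349--3368.

\bibitem{Sch} R. Schneider, \emph{Convex Bodies: The Brunn--Minkowski Theory}, 2nd ed., Cambridge University Press, 2014.

\bibitem{SS} R.H. Schonmann and S.B. Shlosman, Wulff droplets and the metastable relaxation of kinetic Ising models, \emph{Comm. Math. Phys.} \textbf{194} (1998), 389--462.

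\end{thebibliography}

\end{document}
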